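\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathrsfs,titlesec}
\usepackage[margin=2.5cm]{geometry}
\setlist[enumerate]{topsep=2pt,noitemsep,label=\textup{(\arabic*)}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{MainThm}{Main Theorem}
\numberwithin{equation}{subsection}
\titleformat{\section}[block]{\filcenter\normalfont\large\bfseries}{\thesection.}{1em}{}
\titleformat{\subsection}[runin]{\normalfont\bfseries}{\thesubsection}{.5em}{}
\titlespacing*{\subsection}{0pt}{\topsep}{.5em}

\newcommand{\mQ}{\mathbb{Q}}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\mZ}{\mathbb{Z}}
\newcommand{\mV}{\mathbb{V}}
\newcommand{\mE}{\mathbb{E}}
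\newcommand{\mH}{\mathbb{H}}
\newcommand{\Af}{\mathbb{A}_{\mathrm f}}
\newcommand{\Ql}{\mQ_\ell}
\newcommand{\Qlbar}{\overline{\mQ}_\ell}
\newcommand{\cX}{\mathscr{X}}
\newcommand{\cY}{\mathscr{Y}}
\newcommand{\cW}{\mathscr{W}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\motH}{\mathbf{H}}
\newcommand{\motT}{\mathbf{T}}
\newcommand{\motV}{\mathbf{V}}
\newcommand{\GB}{G_{\mathrm B}}
\newcommand{\Gmot}{G_{\mathrm{mot}}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\begin{center}
\textbf{\Large ON THE MOTIVIC MUMFORD-TATE CONJECTURE}
\medskip

\textbf{\Large FOR VARIETIES WITH $h^{2,0}=1$}
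\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{6mm}

\begin{quote}\small
\textbf{Abstract.} We show that if a variety with $h^{2,0}=1$ lies in a family with non-constant periods, then its second cohomology is an abelian motive in the sense of Andr\'e. This strengthens a theorem of Moonen to the motivic and adelic Mumford-Tate conjectures. For surfaces with $p_g=1$ we remove the hypothesis on the periods in the whole range $K^2\leq 9-4q$, and we reduce the case of an arbitrary surface with $p_g=1$ to that of finitely many rigid surfaces.
\end{quote}
\vspace{4mm}

\section*{Introduction}

\subsection{}
Three algebraic groups act on the cohomology of a complex projective manifold: the Mumford-Tate group~$\GB$, the connected $\ell$-adic monodromy group~$G_\ell^0$ of a model over a finitely generated field, and the motivic Galois group~$\Gmot$ of Andr\'e~\cite{AndreMot}. The Mumford-Tate conjecture says that the first two agree. Its motivic form says that all three do.

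Moonen~\cite{Moonen} proved the Mumford-Tate conjecture in degree~$2$ for varieties with $h^{2,0}=1$ that can be deformed so that their periods vary. He left the motivic form open. His hypothesis also has to be checked on each component of a moduli space, and for most surfaces no description of these components is available. Our main result addresses both points.

\begin{MainThm}
Let $X$ be a non-singular projective variety over~$\mC$ with $h^{2,0}(X)=1$, and let $\motH=\motH^2(X)(1)$. Suppose that one of the following conditions holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $X$ is a fibre of a smooth projective morphism $f\colon\cX\to S$, with $S$ non-singular and connected, for which $R^2f_*\mQ$ is not isotrivial.
\item $X$ is a surface whose minimal model satisfies $K^2\leq 9-4q$.
\end{enumerate}
Then $\motH$ is an abelian motive. We have $\Gmot(\motH)=\GB(\motH)$, and $G^0_\ell(\motH)=\GB(\motH)\otimes\Ql$ for every~$\ell$. Over a sufficiently large finitely generated field of definition, the image of the adelic Galois representation is an open subgroup of $\GB(\motH)(\Af)$.
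\end{MainThm}

Case~(a) is a special case of Theorem~\ref{FamilyThm}. That theorem applies to subvariations of K3 type that are not known to be cut out by an algebraic, or even a motivated, projector. It also applies to the fourth cohomology of Fano varieties.

\subsection{}
For K3 surfaces, and for hyperk\"ahler varieties with $b_2>3$, the motive $\motH^2$ is abelian by work of Andr\'e~\cite{AndreK3}, who built on Deligne's paper~\cite{DelK3}. The adelic statement for K3 surfaces is due to Cadoret and Moonen~\cite{CM}.

In the situation of~(a), what was known depends on the field~$E$ of endomorphisms of the generic transcendental Hodge structure. If $E$ is a CM-field, Moonen's methods show that the motive is abelian; see \cite[\S2.2]{HYZ}. If $E$ is totally real, they give this only for certain motives obtained by a norm construction. Hamacher, Yang and Zhao point out in the introduction of~\cite{HYZ} that the motive itself was not known to be abelian, and they work around this. Our proof makes no distinction between the two cases.

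\subsection{}
Condition~(b) holds for all surfaces with $p_g=1$ that are not of general type. For surfaces of general type it says that $q=0$ and $K^2\leq 9$, or that $q=1$ and $K^2\leq 5$. This is exactly the range in which the standard lower bound for the number of moduli is positive; see~\ref{NumberOfModuli}. Having moduli does not in itself give~(a), because the period map of these surfaces can have fibres of positive dimension.

Previously the Mumford-Tate conjecture was known for particular families, notably those in \cite[Theorem~9.4]{Moonen}; see also \cite{Lyons} and~\cite{PP}. All families in Moonen's list satisfy~(b), except one class that consists of quotients of products of curves.

One would like to have the Main Theorem with no hypothesis besides $h^{2,0}=1$. We do not prove this. For surfaces we show in Theorem~\ref{RigidThm} that what remains is a question about finitely many rigid surfaces of general type, each having $K^2\geq 10-4q$. In higher dimension we do not treat varieties whose periods cannot be made to vary.

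\subsection{}
The proof of~(a) is short. The Kuga-Satake correspondence is a global section~$u$ of a local system, and the motivic Galois group acts on the space of such sections. Deligne, Andr\'e and Moonen control this action by determining the monodromy group. We observe instead that for $\gamma$ in the motivic Galois group, $\gamma(u)-u$ kills every Hodge class in every fibre, and that these classes generate the local system. The idea of passing to a fibre with an extra divisor class is taken from \cite[6.6 and~7.5]{Moonen}. The fact that there are enough such classes comes from a well-known argument of M.~Green.

\subsection{}
For~(b), suppose that the transcendental motive~$\motT$ of a surface is not abelian. By~(a), every deformation of the surface has constant periods. We show that $\motT$ then survives on some component of every stable degeneration. On the other hand, a variant of Miyaoka's argument for the positivity of~$c_2$ shows that a non-trivial family with constant periods has to degenerate. The component that carries~$\motT$ has smaller~$K^2$, and by induction we arrive at a rigid surface.

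In this process the irregularity may jump from $0$ to~$1$, and irregular surfaces are only known to have moduli if $K^2\leq 5$. To reach $K^2\leq 9$ for regular surfaces, we prove that such a jump produces an elliptic curve of small degree. Contracting this curve gives a singular surface which is again regular, and we carry out the induction in a class that contains such surfaces.

\subsection{}
Section~\ref{Review} recalls what we need about motives. In Section~\ref{K3type} we deduce the assertions about Galois representations from the fact that the motive is abelian. Case~(a) is proven in Section~\ref{NL}. Sections \ref{Degen} and~\ref{Complete} are about degenerations and about complete families, and they are combined in Section~\ref{Surfaces} to prove case~(b).

\subsection{}
\textit{Notation and conventions.} (a) All varieties are over~$\mC$. A polarizable $\mQ$-Hodge structure is of K3 type if it is of type $(1,-1)+(0,0)+(-1,1)$ with $h^{1,-1}=1$. A variation of Hodge structure (VHS) is always polarizable and admits a lattice. It is isotrivial if its period map is constant. This is equivalent to saying that it becomes constant on a finite \'etale cover.

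(b) If $X$ is a non-singular projective surface, $\motT(X)\subset\motH^2(X)(1)$ is the orthogonal complement of the divisor classes. It is a birational invariant. It is zero if $p_g=0$, and its Hodge realization is simple if $p_g=1$. For an irreducible singular surface~$Z$, we write $\motT(Z)$ and $p_g(Z)$ for the invariants of a resolution.

(c) The numbering in references to \cite{Moonen} is that of the first arXiv version.


\section{Review of motivated cycles}\label{Review}

\subsection{}
We use the category of motives of~\cite{AndreMot} over~$\mC$, which is semisimple and Tannakian. Let $\cG$ be its Tannaka group for the Betti realization. A rational cohomology class is motivated if and only if it is $\cG$-invariant, and algebraic classes are motivated. For a motive~$\motV$ with Betti realization~$V$, the group $\Gmot(\motV)$ is the image of~$\cG$ in $\GL(V)$. We have $\GB(\motV)\subset\Gmot(\motV)$ and $G_\ell^0(\motV)\subset\Gmot(\motV)\otimes\Ql$. The group $G^0_\ell(\motV)$ does not depend on the model used to define it; see \cite[\S1]{Moonen}.

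\subsection{}\label{AbMot}
A motive is abelian if it lies in the Tannakian subcategory generated by abelian varieties. By \cite[Th\'eor\`eme~0.6.2]{AndreMot}, every Hodge class in an abelian motive is motivated. Hence $\GB=\Gmot$ for abelian motives, their sub-Hodge structures are submotives, and the Hodge realization is fully faithful on them.

\subsection{}\label{FixedPart}
Let $g\colon\cY\to S$ be smooth and projective, with $S$ non-singular, connected and quasi-projective. Let $P$ be any non-singular projective compactification of~$\cY$. By \cite[4.1.1]{DelHodge}, the map $H^j(P,\mQ)\to H^0(S,R^jg_*\mQ)$ is surjective. Its kernel is the kernel of the restriction to any one fibre, and is therefore a submotive. So $\cG$ acts on $H^0(S,R^jg_*\mQ)$, and evaluation at~$s$ is $\cG$-equivariant for every $s\in S$. (This is \cite[\S5.1]{AndreMot}.)

In particular, a section of $R^{2i}g_*\mQ(i)$ that is motivated at one point is motivated at all points. By semisimplicity it then comes from a motivated class on~$P$. Using the K\"unneth formula and Poincar\'e duality, we may apply these remarks to homomorphisms between the cohomology local systems of two smooth projective families over~$S$.

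\subsection{}\label{KS}
Let $\mV$ be a VHS of K3 type over~$S$. We apply the Kuga-Satake construction (\cite[\S\S4--5]{DelK3}, \cite[\S5]{AndreK3}) to $\mV\oplus\mQ_S$. The even Clifford algebra of this variation is isomorphic to $\wedge^{\mathrm{even}}(\mV\oplus\mQ_S)\cong\wedge^\bullet\mV$. After replacing~$S$ by a connected finite \'etale cover, we therefore get a polarized abelian scheme $a\colon A\to S$ such that $\wedge^\bullet\mV$ is a direct summand of $\underline{\End}(R^1a_*\mQ)$. It is then also a direct summand of $R^2(a\times a)_*\mQ(1)$.

If $S$ is a point and $V=\mV$, the Mumford-Tate group $\GB(A)$ is the inverse image of $\GB(V)$ in the Clifford group. Thus it is an extension of $\GB(V)$ by the group of homotheties.


\section{Abelian motives of K3 type}\label{K3type}

\subsection{}\label{Inputs}
The result of this section is a variant of arguments in \cite{AndreK3}, \cite{Moonen} and~\cite{CM}. We include a proof because we need it for motives that are not given in a family. It uses the following theorems.
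\begin{enumerate}
\item (Zarhin~\cite{Zarhin}.) Let $V$ be a Hodge structure of K3 type without non-zero Hodge classes, and let $E=\End(V)$. Either $E$ is a totally real field, $\dim_E(V)\geq3$, and $\GB(V)$ is the Weil restriction of the special orthogonal group of~$V$ over~$E$; or $E$ is a CM-field and $\GB(V)$ is the Weil restriction of the unitary group.
\item (Faltings~\cite{Faltings}.) For an abelian variety~$B$, the group $G^0_\ell\bigl(\motH^2(B)(1)\bigr)$ is reductive, and its invariants are spanned by divisor classes.
\item (Pink \cite[Theorem~3.18]{Pink}, in the form \cite[Theorem~2.4]{Moonen}.) Over~$\Qlbar$, the group in~(2) is generated by cocharacters whose weights on $H^2(B)(1)$ lie in $\{-1,0,1\}$.
\item (Cadoret and Moonen \cite[Theorem~A and \S2]{CM}.) Suppose $B$ satisfies the Mumford-Tate conjecture, and suppose the Galois conjugates of the class of the Hodge cocharacter generate the algebraic fundamental group $\pi_1\bigl(\GB(B)\bigr)$. Then, over a sufficiently large finitely generated field, the adelic Galois image is open in $\GB(B)(\Af)$.
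\end{enumerate}

\begin{theorem}\label{AbK3}
Let $\motV$ be an abelian motive whose Hodge realization is of K3 type. Then $\Gmot(\motV)=\GB(\motV)$, and $G_\ell^0(\motV)=\GB(\motV)\otimes\Ql$ for all~$\ell$. Over a sufficiently large finitely generated field, the adelic Galois image is open in $\GB(\motV)(\Af)$.
\end{theorem}

\begin{proof}
The first assertion is~\ref{AbMot}. Splitting off copies of the unit motive, we may assume that $V$ has no non-zero Hodge classes. Let $A$ be as in~\ref{KS}. By~\ref{AbMot}, $\wedge^\bullet\motV$ is a submotive of $\motH^2(A\times A)(1)$.

Extend scalars to~$\Qlbar$, and write $G\subset G'$ for $G^0_\ell(\motV)\subset\GB(\motV)$. The space~$V$ is now the direct sum of the eigenspaces~$V_\sigma$ of~$E$. In the totally real case $G'$ is the product of the groups $G'_\sigma=\SO(V_\sigma)$. In the CM case $V_{\bar\sigma}=V_\sigma^\vee$, and $G'$ is the product of the groups $G'_\sigma=\GL(V_\sigma)$, with one factor for each pair $\{\sigma,\bar\sigma\}$. By \ref{Inputs}(2), $G$ is reductive and has the same invariants as~$G'$ in $\wedge^\bullet V$.

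We first show that $V_\sigma$ is an irreducible $G$-module. In the CM case this holds because $\End(V_\sigma)=V_\sigma\otimes V_{\bar\sigma}$ is a summand of $\wedge^2V$. In the totally real case, let $U\subsetneq V_\sigma$ be an irreducible submodule. It is either non-degenerate or totally isotropic. In the first case $\det(U)\subset\wedge^{\dim U}V_\sigma$ is fixed by the connected group~$G$. In the second case, let $p$ be a $G$-equivariant projector onto~$U$. Its adjoint~$p^*$ vanishes on~$U$, so $p-p^*$ is a non-zero invariant in $\wedge^2V_\sigma$. Both cases are impossible, since $\SO(V_\sigma)$ has no invariants in $\wedge^jV_\sigma$ for $0<j<\dim(V_\sigma)$.

By \ref{Inputs}(3), $G$ is generated by cocharacters whose weights on $\wedge^\bullet V$ are at most~$1$. As $V$ is self-dual, such a cocharacter is either trivial or has $1$ and~$-1$ as its only non-zero weights on~$V$, each with multiplicity one. In the latter case it lies in a single factor of~$G'$. Fix~$\sigma$. Since $V^G=0$, one of these cocharacters, say~$\nu$, is non-trivial on~$V_\sigma$. Inverting~$\nu$ if necessary, we have a vector $0\neq v\in V_\sigma$ of weight~$1$.

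Let $\fg$ and $\fh$ be the Lie algebras of $G$ and~$G'_\sigma$, and indicate weight spaces for~$\nu$ by superscripts. The weights on these Lie algebras lie in $\{-1,0,1\}$, and $\fg^{\pm1}\subset\fh^{\pm1}$. The line spanned by~$v$ is stable under $\fg^0\oplus\fg^1$, so irreducibility gives $\fg^{-1}v=V_\sigma^0$. The map $\fh^{-1}\to V_\sigma^0$, $x\mapsto xv$, is bijective. Hence $\fg^{-1}=\fh^{-1}$, and then $\fg^1=\fh^1$ because $\fg$ is reductive. These two spaces and the Lie algebra of the image of~$\nu$ generate~$\fh$. So $G$ contains every~$G'_\sigma$, and $G=G'$.

The group $G^0_\ell(A)\subset\GB(A)\otimes\Ql$ contains the homotheties~\cite{BogHom}, so it follows that $A$ satisfies the Mumford-Tate conjecture. By~\ref{KS} we have an exact sequence
\[
0\to\mZ\to\pi_1\bigl(\GB(A)\bigr)\to\pi_1\bigl(\GB(V)\bigr)\to0 .
\]
The last group is a sum of copies of $\mZ/2\mZ$ or of~$\mZ$, one for each factor~$G'_\sigma$. The Hodge cocharacter~$\mu$ generates one summand, and the Galois group permutes the summands transitively. The subgroup~$\mZ$ is generated by the class of the weight cocharacter~$\mu\bar\mu$. So \ref{Inputs}(4) applies to~$A$. Finally, $\GB(A)\to\GB(V)$ is surjective with connected kernel, and hence is an open map on $\Af$-points.
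\end{proof}


\section{Noether-Lefschetz loci and the Kuga-Satake correspondence}\label{NL}

\subsection{}
The next lemma is a form of Green's density criterion; cf.\ \cite[Proposition~5.20]{Voisin}.

\begin{lemma}\label{Span}
Let $\mV$ be a non-isotrivial VHS of K3 type over a connected non-singular variety~$S$. If a local subsystem of $\mV\otimes\mC$ contains the Hodge classes of~$\mV_s$ for all $s\in S$, it is all of $\mV\otimes\mC$.
\end{lemma}

\begin{proof}
Choose a small disc in~$S$, with coordinate~$t$, on which the period map has non-zero derivative at $t=0$. Identify the fibres over the disc with a fixed polarized space $(V,\phi)$. Let $\omega(t)$ be a holomorphic generator of~$V_t^{1,-1}$. A real vector~$v$ is of type $(0,0)$ at~$t$ if and only if $\phi\bigl(v,\omega(t)\bigr)=0$.

The vector $\omega'(0)$ lies in $V_0^{1,-1}\oplus V_0^{0,0}$ and has a non-zero second component. So there is a real vector $v_0\in V_0^{0,0}$ with $\phi\bigl(v_0,\omega'(0)\bigr)\neq0$. The function $\phi\bigl(v_0,\omega(t)\bigr)$ has a simple zero at $t=0$. By Rouch\'e's theorem, $\phi\bigl(v,\omega(t)\bigr)$ has a zero in the disc for all $v$ in a neighbourhood of~$v_0$ in~$V_\mR$. Each rational vector in this neighbourhood is thus a Hodge class in some fibre, and these vectors span~$V$.
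\end{proof}

\begin{theorem}\label{FamilyThm}
Let $f\colon\cX\to S$ be smooth and projective, with $S$ non-singular and connected. Let $\mV\subset R^{2i}f_*\mQ(i)$ be a non-isotrivial sub-VHS of K3 type. Assume that, for every $s\in S$, the Hodge classes in~$\mV_s$ are motivated classes on~$\cX_s$. This is automatic if $i=1$, and also if $i=2$ and the Chow group of $0$-cycles of each fibre is supported in dimension at most~$3$.

Then every fibre~$\mV_s$ is the realization of an abelian submotive of $\motH^{2i}(\cX_s)(i)$. In particular, the conclusions of Theorem~\textup{\ref{AbK3}} hold for it.
\end{theorem}

\begin{proof}
In the two stated cases the Hodge classes are algebraic, by the Lefschetz theorem and by \cite[Theorem~1]{BS}, respectively.

We may replace~$S$ by a connected finite \'etale cover of an affine neighbourhood of a given point. So we may assume that we have $a\colon A\to S$ as in~\ref{KS}. Put $\mE=R^2(a\times a)_*\mQ(1)$ and $\mH=R^{2i}f_*\mQ(i)$, and choose a decomposition $\mE=\mV\oplus\mV'$ as a VHS. Let $u\colon\mE\to\mH$ be the projection onto~$\mV$ followed by the inclusion of~$\mV$ in~$\mH$.

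Let $\gamma\in\cG(\mC)$. By~\ref{FixedPart} there is a homomorphism of local systems $\delta=\gamma(u)-u$ from $\mE\otimes\mC$ to $\mH\otimes\mC$ whose fibre at each point~$s$ is
\[
\delta_s=\gamma\circ u_s\circ\gamma^{-1}-u_s .
\]
By~\ref{AbMot}, the subspace $\mV'_s\otimes\mC$ is stable under~$\gamma$, so $\delta$ vanishes on~$\mV'$. Now let $v\in\mV_s\subset\mE_s$ be a Hodge class. Then $\gamma$ fixes~$v$ by~\ref{AbMot}, and it fixes $u_s(v)$ by assumption. Hence $\delta_s(v)=0$. The kernel of~$\delta$ is a local system, so Lemma~\ref{Span} shows that $\delta$ vanishes on~$\mV$ too.

Thus every $u_s$ is $\cG$-equivariant. It is therefore a morphism of motives $\motH^2(A_s\times A_s)(1)\to\motH^{2i}(\cX_s)(i)$, and its image is the required submotive.
\end{proof}

\subsection{}\label{Sums}
Taking $\mV=R^2f_*\mQ(1)$ gives case~(a) of the Main Theorem.

Commelin has proven that the abelian motives that satisfy the Mumford-Tate conjecture form a Tannakian subcategory \cite[Theorem~10.3]{Commelin}. So we also get the motivic Mumford-Tate conjecture for $\motH^2(\cX_s)$, with $h^{2,0}$ arbitrary, whenever $R^2f_*\mQ(1)$ is a sum of non-isotrivial variations of K3 type.


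\section{Degenerations of surfaces with $p_g=1$}\label{Degen}

\subsection{}\label{CS}
Let $S$ be a connected non-singular curve, let $0\in S$, and put $S^\circ=S\setminus\{0\}$. Let $g\colon\cY\to S$ be a projective family of connected surfaces that is smooth over~$S^\circ$ and semistable at~$0$. This means that $\cY$ is non-singular and that $\cY_0=\sum Y_i$ is a reduced divisor with simple normal crossings. The local monodromy is then unipotent. We use two consequences of the Clemens-Schmid sequence~\cite{Morrison}.
\begin{enumerate}
\item For $t\neq0$ we have $\sum p_g(Y_i)\leq p_g(\cY_t)$, with equality if and only if the local monodromy on $H^2(\cY_t,\mQ)$ is trivial. In that case the VHS on~$S^\circ$ extends to~$S$.
\item Let $U$ be a small disc around~$0$ and let $0\neq t\in U$. The kernel of $H^2(\cY_0,\mQ)=H^2(\cY_U,\mQ)\to H^2(\cY_t,\mQ)$ is spanned by the classes of the divisors~$Y_i$.
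\end{enumerate}

\begin{lemma}\label{Specialize}
In this situation, let $h\colon\cW\to S$ be smooth and projective. Let $u\colon R^2h_*\mQ\to R^2g_*\mQ$ be a surjective homomorphism of local systems on~$S^\circ$ that is motivated at one point. Then each $\motT(Y_i)$ is a quotient of $\motH^2(\cW_0)(1)$.
\end{lemma}

\begin{proof}
The variety $\cW\times_S\cY$ is non-singular. Let $P$ be a non-singular projective compactification of it. By~\ref{FixedPart}, $u$ is induced by a motivated class~$\tilde u$ on~$P$. The restriction of~$\tilde u$ to $\cW_0\times Y_i$ gives a morphism of motives $c_i\colon\motH^2(\cW_0)\to\motH^2(Y_i)$.

Pulling back to $\cW_U\times_U\cY_U$, multiplying by~$\tilde u$, and integrating over the fibres of the smooth proper projection to~$\cY_U$, we get a map
\[
c\colon H^2(\cW_0,\mQ)=H^2(\cW_U,\mQ)\longrightarrow H^2(\cY_U,\mQ)=H^2(\cY_0,\mQ).
\]
Integration over the fibres commutes with base change. So $c$ followed by restriction to~$Y_i$ is~$c_i$, and $c$ followed by restriction to~$\cY_t$ is~$u_t$. Since $u_t$ is surjective, \ref{CS}(2) shows that $H^2(\cY_0,\mQ)$ is spanned by the image of~$c$ and by classes of line bundles.

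A transcendental class on~$Y_i$ has degree zero on each curve. By the Mayer-Vietoris sequence it extends to~$\cY_0$. It therefore lies in the image of~$c_i$ modulo divisor classes.
\end{proof}

\subsection{}\label{Families}
Now let $\cX\to S$ be a flat projective family of reduced surfaces over a connected non-singular curve, with irreducible general fibre. A resolution of~$\cX$ is smooth over a dense open subset of~$S$. We say that $\cX/S$ has \emph{constant periods} if the VHS on the second cohomology over this subset is isotrivial. This depends only on the birational class of the generic fibre and is not affected by finite base change.

By a semistable model at $s\in S$ we mean a family as in~\ref{CS} that maps birationally onto the pull-back of~$\cX$ to an open subset of a finite cover of~$S$, with $0$ lying over~$s$. Such models exist by the semistable reduction theorem. As $\cX_s$ is reduced, each of its components is birational to one of the~$Y_i$.

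\begin{proposition}\label{Survives}
In the situation of\/~\textup{\ref{Families}}, suppose that the general fibre has $p_g\leq1$. Let $Z$ be a component of some fibre such that $\motT(Z)$ is not abelian. Then $\cX/S$ has constant periods, and the special fibre of any semistable model, at any point of~$S$, has a component~$Y$ with $\motT(Y)\cong\motT(Z)$.
\end{proposition}

\begin{proof}
Take a semistable model $g\colon\cY\to S'$ at the point under~$Z$. We have $p_g(Z)>0$. By \ref{CS}(1), the smooth fibres have $p_g=1$, and $R^2g_*\mQ(1)$ extends from $S'\setminus\{0\}$ to a VHS~$\mV$ of K3 type on~$S'$.

Suppose $\mV$ is not isotrivial. After replacing~$S'$ by an \'etale neighbourhood of~$0$, \ref{KS} gives an abelian scheme $a\colon A\to S'$ and a surjection of variations $R^2(a\times a)_*\mQ(1)\to\mV$. By Theorem~\ref{FamilyThm} and~\ref{AbMot}, it is motivated at all points $t\neq0$. Lemma~\ref{Specialize} then shows that $\motT(Z)$ is a quotient of $\motH^2(A_0\times A_0)(1)$, which is a contradiction. So the periods are constant.

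Now let $g\colon\cY\to S'$ be any semistable model. Its local monodromy on~$H^2$ is unipotent and finite, hence trivial. By \ref{CS}(1) there is a unique component~$Y$ of~$\cY_0$ with $p_g(Y)=1$. On an \'etale neighbourhood of~$0$ the VHS is constant. Fix a general point~$t$ and apply Lemma~\ref{Specialize} to the constant family with fibre~$\cY_t$, taking for~$u$ the isomorphism that is the identity at~$t$. We find that $\motT(Y)$ is a quotient of $\motH^2(\cY_t)(1)$, so $\motT(Y)\cong\motT(\cY_t)$. This holds in particular for the first model, where $Y$ is birational to~$Z$, and the proposition follows.
\end{proof}

\begin{corollary}\label{NotGT}
If $X$ is a projective surface with $p_g=1$ that is not of general type, then $\motT(X)$ is abelian.
\end{corollary}

\begin{proof}
We may assume $X$ is non-singular and minimal. The assertion is clear for abelian surfaces, and for K3 surfaces it is proven in~\cite{AndreK3}. Otherwise there is an elliptic fibration $X\to C$. Let $J\to C$ be its Jacobian fibration. The two have the same fundamental line bundle~$L$, so $p_g(J)=h^0(C,\omega_C\otimes L)=p_g(X)=1$. A multisection gives a dominant rational map $X\dashrightarrow J$, and hence $\motT(J)\cong\motT(X)$.

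If $\deg(L)=0$ then $J$ is dominated by a product of curves. If $\deg(L)>0$ then $g(C)+\deg(L)=2$. For $g(C)=0$ the surface~$J$ is a K3 surface. For $g(C)=\deg(L)=1$ the Weierstrass models form an irreducible family, whose period map is dominant by the main result of~\cite{EGW}. So the Weierstrass model of~$J$ lies in a one-parameter family that does not have constant periods, and Proposition~\ref{Survives} applies.
\end{proof}


\section{Complete families of surfaces of general type}\label{Complete}

\subsection{}\label{Stable}
A stable surface is a connected projective surface with semi-log canonical singularities and ample canonical class. We call it \emph{canonical} if it has only rational double points. A stable family over a non-singular curve is a flat projective morphism $\cX\to S$ with stable fibres such that $K_{\cX/S}$ is $\mQ$-Cartier. This notion is preserved by finite base change. We refer to \cite{KSB}, \cite{KolSing} and~\cite{KolFam} for the following facts.
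\begin{enumerate}
\item Stable surfaces have finite automorphism groups. Those with given $K^2$ and~$\chi$ have a projective coarse moduli space~$\Mbar$, in which the canonical surfaces and the normal surfaces form open subsets. Every complete irreducible curve in~$\Mbar$ comes from a stable family over a complete non-singular curve.
\item In a stable family the numbers $K^2$ and $h^i(\cO)$ are constant. If the general fibre is normal, the pairs $(\cX,\cX_s)$ are log canonical. If the general fibre is canonical, $\cX$ has canonical singularities.
\item Let $Z^\nu$ be the normalization of a component of a stable surface~$Z$, and let $\Delta\subset Z^\nu$ be the conductor. Then $(Z^\nu,\Delta)$ is log canonical, $K_{Z^\nu}+\Delta$ is ample, and $(K_{Z^\nu}+\Delta)^2\leq K_Z^2$. The map $Z^\nu\setminus\Delta\to Z$ is an open immersion. In particular $Z=Z^\nu$ if $\Delta=0$.
\end{enumerate}

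\begin{lemma}\label{NotContracted}
Let $\cX\to S$ be a stable family with normal general fibre. Let $Y$ be a component with $p_g(Y)>0$ of the special fibre of a semistable model at~$s$. Then $Y$ is birational to a component of~$\cX_s$.
\end{lemma}

\begin{proof}
We may assume that the base change has been made. Let $\cX'\to\cX$ be a dlt modification of $(\cX,0)$; see \cite[1.34]{KolSing}. It extracts only divisors of discrepancy~$-1$. None of these lies over~$s$, because $(\cX,\cX_s)$ is log canonical. So if $Y$ is exceptional over~$\cX$, it is exceptional over~$\cX'$. The fibres of a proper birational morphism onto a variety underlying a dlt pair are rationally chain connected~\cite{HM}. Hence $Y$ would be uniruled, contradicting $p_g(Y)>0$.
\end{proof}

The next result is what forces families with constant periods to degenerate. The second and third steps of its proof adapt Miyaoka's argument in~\cite{MiyChern}.

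\begin{proposition}\label{Positive}
Let $f\colon\cX\to S$ be a stable family over a complete curve such that $S\to\Mbar$ is not constant. Suppose that all fibres are normal and Gorenstein, and that the general fibre is canonical. Then
\[
\chi_f:=\deg(f_*\omega_{\cX/S})-\deg(R^1f_*\omega_{\cX/S})>0,
\]
and $\cX/S$ does not have constant periods.
\end{proposition}

\begin{proof}
After a finite base change we may assume that $d=\deg(\omega_S)\geq0$ and that $\cX$ has a resolution that is semistable over~$S$. The threefold~$\cX$ has canonical Gorenstein singularities. These are rational, so the sheaves $R^if_*\omega_{\cX/S}$ can be computed on the semistable resolution and are canonical extensions of Hodge bundles. In particular $R^2f_*\omega_{\cX/S}=\cO_S$ and $\deg(R^1f_*\omega_{\cX/S})\geq0$, while $\deg(f_*\omega_{\cX/S})=0$ if the periods are constant. So it suffices to prove that $\chi_f>0$.

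Write $L=K_{\cX/S}$, and let $F$ be a general fibre. As the family has maximal variation and $F$ is canonical, $f_*\cO(rL)$ is big for $r$ sufficiently divisible \cite[Theorem~8.1]{KP}. On a curve this means that it is ample. Hence $L$ is ample. So is $K_\cX\equiv L+dF$, and in particular $\cX$ is not uniruled.
\smallskip

\emph{Step 1: Riemann-Roch.} Choose a projective resolution $\pi\colon\cY\to\cX$ that is an isomorphism over the non-singular locus and is the minimal resolution on the generic fibre. All fibres of~$f$ have isolated singularities. So there is a finite set $\Sigma\subset\cX$ such that, outside $\pi^{-1}(\Sigma)$, the morphism~$\pi$ is crepant and $\cY\to S$ is smooth. We use the same symbols for Cartier divisors on~$\cX$ and for their pull-backs.

The divisor $K_\cY-K_\cX$ is contracted to points. Riemann-Roch on~$\cY$ therefore gives $\chi(K_\cX)-\chi(\cO_\cX)=K_\cX\cdot c_2(\cY)/12$. By Serre duality on~$\cX$ this becomes
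\[
24\,\chi(\omega_\cX)=(L+dF)\cdot c_2(\cY).
\]
Let $H\subset\cY$ be the inverse image of a general member of $|mL|$, with $m$ large. It is a non-singular projective surface disjoint from $\pi^{-1}(\Sigma)$. The restriction~$E$ of $\Omega^1_{\cY/S}$ to~$H$ is a vector bundle of rank~$2$ with $c_1(E)=L$, and
\[
L\cdot c_2(\cY)=\tfrac1m\,c_2(E)+dK_F^2,\qquad F\cdot c_2(\cY)=12\chi(\cO_F)-K_F^2 .
\]
The Leray spectral sequence gives $\chi(\omega_\cX)=\chi_f+\frac d2\,\chi(\cO_F)$. Together these formulas show that $c_2(E)=24m\,\chi_f$.
\smallskip

\emph{Step 2: quotients have positive degree.} Let $\cE$ be the reflexive hull of $\Omega^1_{\cX/S}$, and let $\cM$ be a torsion-free quotient of~$\cE$ of rank one. Outside codimension~$2$, it is a quotient of~$\Omega^1_\cX$. As $\cX$ is not uniruled, Miyaoka's generic semipositivity theorem~\cite{MiyFol} gives $c_1(\cM)\cdot L_1\cdot L_2\geq0$ for all ample classes $L_1$ and~$L_2$. Take $L_1=L$ and $L_2=L-\epsilon F$, with $\epsilon>0$ small and rational. Then
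\[
c_1(\cM)\cdot L^2\ \geq\ \epsilon\, c_1(\cM)\cdot L\cdot F\ \geq\ \tfrac{\epsilon}{2}\,K_F^2\ >\ 0 .
\]
The second inequality holds because the cotangent sheaf of the canonical surface~$F$ is $K_F$-semistable~\cite{Enoki}.

We also have $c_1(\cE)\cdot L^2=L^3>0$. So all Harder-Narasimhan slopes of~$\cE$ with respect to~$L$ are positive. By the restriction theorem~\cite{Flenner}, the same is true on the intersection of two general members of~$|mL|$. It follows that every torsion-free quotient of~$E$ of rank one has positive degree with respect to $L|_H$.
\smallskip

\emph{Step 3: $c_2(E)>0$.} We now work on~$H$, where $L$ is nef and $L^2>0$. If $4c_2(E)\geq L^2$ we are done. Otherwise Bogomolov's instability theorem~\cite{BogVB} gives an exact sequence
\[
0\to N\to E\to M\otimes I\to0,
\]
where $N$ and $M$ are line bundles, $I$ is an ideal of finite colength, and $N-M$ lies in the positive cone. Thus $L=N+M$, and $L\cdot N>L\cdot M>0$ by Step~2. The Hodge index theorem gives $M^2\leq(L\cdot M)^2/L^2$. Therefore
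\[
c_2(E)\ \geq\ N\cdot M\ =\ L\cdot M-M^2\ \geq\ \frac{(L\cdot M)(L\cdot N)}{L^2}\ >\ 0 .\qedhere
\]
\end{proof}

\subsection{}\label{Mild}
A normal surface singularity is simple elliptic of degree~$e$ if the exceptional locus of its minimal resolution is a non-singular elliptic curve of self-intersection~$-e$. It is Gorenstein, and for $e\leq3$ it is a hypersurface singularity. In a one-parameter deformation of such a singularity, either the nearby fibres have only rational double points, or the deformation is a family of cones over elliptic curves and has a simultaneous resolution. See \cite{Pinkham} and~\cite{Merindol}.

We call a stable surface \emph{mild} if it is normal and all its singularities are rational double points, except for at most one simple elliptic point.

\begin{corollary}\label{MildCor}
Let $\cX\to S$ be a stable family over a complete curve such that $S\to\Mbar$ is not constant. If all fibres are mild and birational to surfaces of general type, then $\cX/S$ does not have constant periods.
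\end{corollary}

\begin{proof}
If some fibre is canonical, this is Proposition~\ref{Positive}. Otherwise every fibre has exactly one elliptic point, and by~\ref{Mild} these points can be resolved simultaneously. We get a family of surfaces of general type with rational double points. The plurigenera are constant in such a family, so the canonical models of its fibres form a stable family $\cX'\to S$. By Proposition~\ref{Positive} it suffices to show that the fibres of~$\cX'$ are not all isomorphic.

Let $Z$ be a fibre of~$\cX$, let $Y$ be its minimal resolution, and let $D\subset Y$ be the exceptional elliptic curve. Then $Z=\Proj\bigoplus_r H^0\bigl(Y,r(K_Y+D)\bigr)$. This ring is unchanged if we blow up a point of~$Y$ and replace~$D$ by its strict transform. So $Z$ is determined by the minimal model of~$Y$ together with the image of~$D$ in it. A surface of general type contains at most countably many curves of geometric genus~$1$, since such curves cannot move. As the fibres of~$\cX$ represent uncountably many isomorphism classes, so do the fibres of~$\cX'$.
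\end{proof}


\section{The motive of a surface with $p_g=1$}\label{Surfaces}

\begin{lemma}\label{Index}
Let $P$ and $Q$ be nef $\mQ$-divisors on a non-singular projective surface, with $Q^2>0$ and $P-Q$ effective. Then $P^2\geq Q^2$, and equality implies $P=Q$.
\end{lemma}

\begin{proof}
With $R=P-Q$ we have $P^2-Q^2=P\cdot R+Q\cdot R\geq0$. In case of equality, $Q\cdot R=R^2=0$. By the Hodge index theorem $R$ is then numerically trivial, and as it is effective it is zero.
\end{proof}

\begin{proposition}\label{Descent}
Let $Z$ be a mild surface with $h^2(\cO_Z)=1$ such that $\motT(Z)$ is not abelian. Suppose that $[Z]$ is not an isolated point of~$\Mbar$. Then there is a stable surface~$Z_0$ with the following properties.
\begin{enumerate}
\item $Z_0$ is not mild, and it has the same $K^2$ and the same $h^i(\cO)$ as~$Z$.
\item Some component of~$Z_0$ is birational to a minimal surface~$X'$ of general type with $p_g(X')=1$ and $\motT(X')\cong\motT(Z)$.
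\item $K_{X'}^2<K_Z^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \ref{Stable}(1), $Z$ is a fibre of a stable family $\cX\to S$ over a complete curve for which $S\to\Mbar$ is not constant. The general fibre is normal and has $p_g\leq h^2(\cO)=1$. By Proposition~\ref{Survives} and Lemma~\ref{NotContracted}, the periods are constant and every fibre has a component whose transcendental motive is $\motT(Z)$. These components are birational to surfaces of general type, by Corollary~\ref{NotGT}. By Corollary~\ref{MildCor}, some fibre~$Z_0$ is not mild. This gives (1) and~(2).

Let $(Z^\nu,\Delta)$ be the normalization of the relevant component of~$Z_0$, with its conductor. Let $\rho\colon Y\to Z^\nu$ be the minimal resolution and $\pi\colon Y\to X'$ the map to the minimal model. Write
\begin{equation}\label{eq:P}
P=\rho^*(K_{Z^\nu}+\Delta)=K_Y+\Delta_Y .
\end{equation}
Here $\Delta_Y$ is effective because $\rho$ is minimal. By Lemma~\ref{Index} and \ref{Stable}(3) we have $K_{X'}^2\leq P^2\leq K_Z^2$. If $K_{X'}^2=P^2$ then $P=\pi^*K_{X'}$, so $\Delta_Y=0$. This means that $Z_0=Z^\nu$ is a canonical surface, contrary to~(1).
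\end{proof}

\subsection{}\label{NumberOfModuli}
Let $X$ be a minimal surface of general type with $p_g=1$. Then $\chi=2-q\in\{1,2\}$ and $K^2\leq9\chi$. We call~$X$ \emph{rigid} if it gives an isolated point of the moduli space. As the moduli spaces are of finite type, there are only finitely many rigid surfaces with $p_g=1$.

Riemann-Roch gives $h^1(T_X)-h^2(T_X)=10\chi-2K^2$. By \cite{Clemens} or~\cite{Manetti}, the obstructions to deforming~$X$ lie in the kernel of the map $H^2(T_X)\to H^2(\Omega^1_X)$ given by contraction with a non-zero $2$-form. This map has rank~$q$, because its Serre dual is the injection $H^0(\Omega^1_X)\to H^0(\Omega^1_X\otimes\omega_X)$. So the Kuranishi space has dimension at least
\[
10\chi-2K^2+q=20-9q-2K^2 .
\]
This number is positive precisely when $K^2\leq9-4q$. Hence a rigid surface has $K^2\geq10-4q$.

\begin{theorem}\label{RigidThm}
Let $X$ be a minimal projective surface with $p_g=1$. Then either $\motT(X)$ is abelian, or $\motT(X)\cong\motT(X')$ for a rigid minimal surface~$X'$ of general type with $p_g(X')=1$ and
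\[
10-4q(X')\ \leq\ K_{X'}^2\ \leq\ K_X^2 .
\]
In particular, each conclusion of the Main Theorem holds for all surfaces with $p_g=1$ as soon as it holds for the finitely many rigid ones.
\end{theorem}

\begin{proof}
Suppose $\motT(X)$ is not abelian. Among the minimal surfaces with transcendental motive $\motT(X)$, choose~$X'$ with $K^2$ as small as possible. It is of general type by Corollary~\ref{NotGT}. It is rigid by Proposition~\ref{Descent}, applied to its canonical model. The lower bound is~\ref{NumberOfModuli}. The last assertion follows using Theorem~\ref{AbK3}, since the conclusions depend only on~$\motT$.
\end{proof}

\subsection{}\label{UpToFive}
The theorem shows that $\motT(X)$ is abelian whenever $K_X^2\leq5$. Together with Corollary~\ref{NotGT} and Theorem~\ref{AbK3}, this proves case~(b) of the Main Theorem for irregular surfaces and for surfaces that are not of general type. The remaining case follows by applying the next proposition to the canonical model.

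\begin{proposition}\label{UpToNine}
Let $Z$ be a mild surface with only hypersurface singularities, such that $h^1(\cO_Z)=0$, $h^2(\cO_Z)=1$ and $K_Z^2\leq9$. Then $\motT(Z)$ is abelian.
\end{proposition}

\begin{proof}
Let $Z$ be a counterexample for which $n=K_Z^2$ is minimal. The deformations of~$Z$ have tangent space $\Ext^1(\Omega^1_Z,\cO_Z)$ and obstructions in $\Ext^2(\Omega^1_Z,\cO_Z)$. Riemann-Roch holds for local complete intersections, with the virtual tangent bundle in place of the tangent bundle \cite[\S18.3]{Fulton}. As in the non-singular case, it gives
\[
\sum_i(-1)^i\dim\Ext^i(\Omega_Z^1,\cO_Z)=2K_Z^2-10\chi(\cO_Z)=2n-20<0 .
\]
So the deformation space has positive dimension. Since $Z$ is Gorenstein, all its small deformations are stable families. Hence $[Z]$ is not isolated in~$\Mbar$.

Let $Z_0$ and~$X'$ be as in Proposition~\ref{Descent}. We keep the notation of its proof, and put $k=K_{X'}^2<n$. If $q(X')=0$, the canonical model of~$X'$ is a smaller counterexample. So $q(X')=1$, and $k\geq6$ by~\ref{UpToFive}. Let $\alpha\colon Y\to B$ be the albanese map, with $B$ an elliptic curve.
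\smallskip

\emph{Step 1: some component~$D$ of~$\Delta_Y$ with coefficient~$1$ dominates~$B$.} The components of the strict transform of~$\Delta$ have coefficient~$1$ in~$\Delta_Y$. By the classification of log canonical surface singularities \cite[\S3.3]{KolSing}, an exceptional curve of~$\rho$ is rational unless it lies over a simple elliptic point, and in the latter case it also has coefficient~$1$.

So if the claim fails, $\alpha$ descends to a morphism $Z^\nu\to B$ that contracts~$\Delta$ to points. The pull-back of a non-zero class in $H^1(B,\mQ)$ is then a non-zero class in $H^1(Z^\nu,\mQ)$ that comes from $H^1_c(Z^\nu\setminus\Delta,\mQ)$. By \ref{Stable}(3) it comes from $H^1(Z_0,\mQ)$. But this group is zero by the exponential sequence, since $h^1(\cO_{Z_0})=0$. This proves the claim.
\smallskip

\emph{Step 2: $D$ is a non-singular elliptic curve.} The curve~$D$ is not rational. So $C=\pi(D)$ is a curve on~$X'$, and $e=K_{X'}\cdot C\geq1$. Successively contract $(-1)$-curves disjoint from~$D$ until none is left. This gives a factorization $Y\to Y'\to X'$ in which $D$ maps isomorphically to a curve $D'\subset Y'$.

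The divisor $K_{Y'}+D'$ is nef. Indeed, its degree on~$D'$ is $2p_a(D)-2\geq0$, and the only curves on which $K_{Y'}$ is negative are the $(-1)$-curves, all of which meet~$D'$. Let $m_j$ be the multiplicities of the successive strict transforms of~$C$ at the centres of the blow-ups that make up $Y'\to X'$. The total transform of each exceptional curve contains a $(-1)$-curve, so $m_j\geq1$ for all~$j$.

Let $Q$ be the pull-back of $K_{Y'}+D'$ to~$Y$. Intersecting $K_{Y'}+D'$ with $K_{Y'}$ and with~$D'$, we find
\begin{equation}\label{eq:Q}
Q^2=k+e+\sum_j(m_j-1)+2p_a(D)-2 .
\end{equation}
With $P$ as in~\eqref{eq:P}, the difference
\begin{equation}\label{eq:PQ}
P-Q=(\Delta_Y-D)+(K_Y+D-Q)
\end{equation}
is a sum of two effective divisors. By Lemma~\ref{Index} we have $Q^2\leq P^2\leq n\leq9$, and so $Q^2-k\leq3$.

If $e\geq2$, then \eqref{eq:Q} forces $p_a(D)=1$. If $e=1$, the Hodge index theorem gives $C^2\leq1/k<1$, so $p_a(C)\leq1$ and $C$ is itself a non-singular elliptic curve. In both cases $D$ is a non-singular elliptic curve.
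\smallskip

\emph{Step 3: $Q^2<n$.} Otherwise $P=Q$ by Lemma~\ref{Index}, and \eqref{eq:PQ} gives $\Delta_Y=D$. As $P\cdot D=0$ and $P$ is the pull-back of an ample class, $D$ is contracted by~$\rho$. So $\Delta=0$ and $Z_0=Z^\nu$. The image of~$D$ is a simple elliptic point, and $\rho$ is crepant over all other points. Hence $Z_0$ is mild, contrary to its choice.
\smallskip

\emph{Step 4: a smaller counterexample.} We now have $Q^2-k\leq2$. So either $e=1$, or $e=2$ and all $m_j$ equal~$1$. In both cases $C$ is a non-singular elliptic curve with $C^2=-e$, and $k+e=Q^2<n$.

The divisor $K_{X'}+C$ is nef and big. Let $X'\to Z'$ be the map to the log canonical model of $(X',C)$. It contracts~$C$ and the $(-2)$-curves disjoint from~$C$. So $Z'$ is mild, its elliptic point has degree $e\leq2$ and is a hypersurface singularity, and $K_{Z'}^2=k+e<n$. The Leray spectral sequence gives an exact sequence
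\[
0\to H^1(\cO_{Z'})\to H^1(\cO_{X'})\to H^1(\cO_C)\to H^2(\cO_{Z'})\to H^2(\cO_{X'})\to0 .
\]
The map $H^1(\cO_{X'})\to H^1(\cO_C)$ is an isomorphism because $C$ dominates~$B$. Hence $h^1(\cO_{Z'})=0$ and $h^2(\cO_{Z'})=1$. Finally, $\motT(Z')=\motT(X')\cong\motT(Z)$ is not abelian. This contradicts the minimality of~$n$.
\end{proof}

This completes the proof of the Main Theorem.

\begin{corollary}
Let $X_1,\ldots,X_r$ be non-singular projective surfaces with $p_g=1$, each of which satisfies condition \textup{(a)} or~\textup{(b)} of the Main Theorem. Then the motivic Mumford-Tate conjecture holds for $X_1\times\cdots\times X_r$ in all degrees. In particular, all Hodge classes on this product are motivated, hence absolute Hodge, and they span the space of $\ell$-adic Tate classes for every~$\ell$.
\end{corollary}

\begin{proof}
The motive of~$X_j$ lies in the Tannakian category generated by $\motT(X_j)$, the Tate motive, and the $\motH^1$ of the albanese variety. The albanese variety has dimension at most~$2$, so the Mumford-Tate conjecture is known for it. Now apply~\ref{AbMot} and Commelin's theorem quoted in~\ref{Sums}.
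\end{proof}

{\small
\begin{thebibliography}{99}
\setlength{\itemsep}{0pt}

\bibitem{AndreMot} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs.} Publ.\ Math.\ IH\'ES 83 (1996), 5--49.

\bibitem{AndreK3} Y.~Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties.} Math.\ Ann.\ 305 (1996), 205--248.

\bibitem{BS} S.~Bloch, V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles.} Amer.\ J.\ Math.\ 105 (1983), 1235--1253.

\bibitem{BogVB} F.~Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties.} Math.\ USSR Izv.\ 13 (1979), 499--555.

\bibitem{BogHom} F.~Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques.} C.~R.\ Acad.\ Sci.\ Paris 290 (1980), 701--703.

\bibitem{CM} A.~Cadoret, B.~Moonen, \emph{Integral and adelic aspects of the Mumford-Tate conjecture.} J.\ Inst.\ Math.\ Jussieu 19 (2020); arXiv:1508.06426.

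\bibitem{Clemens} H.~Clemens, \emph{Geometry of formal Kuranishi theory.} Adv.\ Math.\ 198 (2005), 311--365.

\bibitem{Commelin} J.~Commelin, \emph{The Mumford-Tate conjecture for products of abelian varieties.} Algebr.\ Geom.\ 6 (2019); arXiv:1804.06840.

\bibitem{DelHodge} P.~Deligne, \emph{Th\'eorie de Hodge II.} Publ.\ Math.\ IH\'ES 40 (1971), 5--57.

\bibitem{DelK3} P.~Deligne, \emph{La conjecture de Weil pour les surfaces K3.} Invent.\ Math.\ 15 (1972), 206--226.

\bibitem{EGW} P.~Engel, F.~Greer, A.~Ward, \emph{Periods of elliptic surfaces with $p_g=q=1$.} arXiv:2308.04563.

\bibitem{Enoki} I.~Enoki, \emph{Stability and negativity for tangent sheaves of minimal K\"ahler spaces.} In: Geometry and analysis on manifolds, Lecture Notes in Math.\ 1339, Springer, 1988.

\bibitem{Faltings} G.~Faltings, \emph{Complements to Mordell.} In: Rational points, Vieweg, 1984.

\bibitem{Flenner} H.~Flenner, \emph{Restrictions of semistable bundles on projective varieties.} Comment.\ Math.\ Helv.\ 59 (1984), 635--650.

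\bibitem{Fulton} W.~Fulton, \emph{Intersection theory.} Second edition, Springer, 1998.

\bibitem{HM} C.~Hacon, J.~McKernan, \emph{On Shokurov's rational connectedness conjecture.} Duke Math.\ J.\ 138 (2007), 119--136.

\bibitem{HYZ} P.~Hamacher, Z.~Yang, X.~Zhao, \emph{On the Tate conjecture for divisors on varieties with $h^{2,0}=1$ in positive characteristics.} arXiv:2207.11904.

\bibitem{KolSing} J.~Koll\'ar, \emph{Singularities of the minimal model program.} Cambridge Univ.\ Press, 2013.

\bibitem{KolFam} J.~Koll\'ar, \emph{Families of varieties of general type.} Cambridge Univ.\ Press, 2023.

\bibitem{KSB} J.~Koll\'ar, N.~Shepherd-Barron, \emph{Threefolds and deformations of surface singularities.} Invent.\ Math.\ 91 (1988), 299--338.

\bibitem{KP} S.~Kov\'acs, Zs.~Patakfalvi, \emph{Projectivity of the moduli space of stable log-varieties and subadditivity of log-Kodaira dimension.} J.\ Amer.\ Math.\ Soc.\ 30 (2017), 959--1021.

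\bibitem{Lyons} C.~Lyons, \emph{The Tate conjecture for a family of surfaces of general type with $p_g=q=1$ and $K^2=3$.} Amer.\ J.\ Math.\ 137 (2015); arXiv:1508.01862.

\bibitem{Manetti} M.~Manetti, \emph{Cohomological constraint on deformations of compact K\"ahler manifolds.} Adv.\ Math.\ 186 (2004), 125--142.

\bibitem{Merindol} J.-Y.~M\'erindol, \emph{Les singularit\'es simples elliptiques, leurs d\'eformations, les surfaces de del Pezzo et les transformations quadratiques.} Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 15 (1982), 17--44.

\bibitem{MiyFol} Y.~Miyaoka, \emph{Deformations of a morphism along a foliation and applications.} In: Algebraic geometry, Bowdoin 1985, Proc.\ Sympos.\ Pure Math.\ 46, Part~1, 1987.

\bibitem{MiyChern} Y.~Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety.} In: Algebraic geometry, Sendai 1985, Adv.\ Stud.\ Pure Math.\ 10, 1987.

\bibitem{Moonen} B.~Moonen, \emph{On the Tate and Mumford-Tate conjectures in codimension one for varieties with $h^{2,0}=1$.} Duke Math.\ J.\ 166 (2017); arXiv:1504.05406.

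\bibitem{Morrison} D.~Morrison, \emph{The Clemens-Schmid exact sequence and applications.} In: Topics in transcendental algebraic geometry, Ann.\ of Math.\ Stud.\ 106, 1984.

\bibitem{PP} G.~Pearlstein, C.~Peters, \emph{A remarkable class of elliptic surfaces of amplitude~$1$ in weighted projective space.} With an appendix by W.~Nijgh. arXiv:2302.09358.

\bibitem{Pink} R.~Pink, \emph{$\ell$-adic algebraic monodromy groups, cocharacters, and the Mumford-Tate conjecture.} J.\ Reine Angew.\ Math.\ 495 (1998), 187--237.

\bibitem{Pinkham} H.~Pinkham, \emph{Deformations of algebraic varieties with $\mathbb{G}_m$ action.} Ast\'erisque 20 (1974).

\bibitem{Voisin} C.~Voisin, \emph{Hodge theory and complex algebraic geometry II.} Cambridge Univ.\ Press, 2003.

\bibitem{Zarhin} Yu.~Zarhin, \emph{Hodge groups of K3 surfaces.} J.\ Reine Angew.\ Math.\ 341 (1983), 193--220.

\end{thebibliography}
}

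\end{document}
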